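\documentclass[12pt]{amsart}
\usepackage[top=1.5in, bottom=1.5in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\bk}{\mathbf k}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[Polynomial and Random Iterates]{A Pointwise Ergodic Theorem for Polynomial and Random Iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}

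\begin{abstract}
Select each positive integer $n$ independently with probability $n^{-\alpha}$, $0<\alpha<1$, and list the selected integers as $a_1<a_2<\cdots$. We show that, almost surely, for every integer polynomial $p$, every pair of commuting measure-preserving transformations $T,S$, and all bounded $f,g$, the averages
\[ \frac1N\sum_{n\le N}T^{p(n)}f\cdot S^{a_n}g \]
converge almost everywhere, and we identify the limit. This confirms a prediction of Frantzikinakis, Lesigne and Wierdl, who treated $p(n)=n$ and $\alpha<1/14$. We also prove pointwise convergence when $p(n)$ is replaced by a second, independent random sequence, provided that one of the two exponents is less than $1/2$. The main step is a metric entropy bound for dual functions, which reduces both theorems to martingale estimates over subexponential families.
\end{abstract}
\maketitle

\section{Introduction}
A basic question of bilinear ergodic theory is whether the averages
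\begin{equation}\label{avg}
A_N(f,g):=\frac1N\sum_{n\le N}T^{b_n}f\cdot S^{a_n}g
\end{equation}
converge almost everywhere. Here $\{a_n\},\{b_n\}\subset\Z$, and $f,g$ are bounded functions on a \emph{commuting system}: a probability space $(X,\mu)$ with two commuting, invertible, measure-preserving transformations $T,S$. When $a_n$ and $b_n$ are polynomials of different degrees, convergence was proved by Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}, following work of Krause, Mirek and Tao \cite{KMT}.

We study the case of random $\{a_n\}$. Let $\{X_n\}$ be independent $\{0,1\}$-valued random variables with means $\sigma_n=n^{-\alpha}$, $0<\alpha<1$. The \emph{random sequence of exponent $\alpha$} is the increasing enumeration $\{a_n(\omega)\}$ of $\{n:X_n(\omega)=1\}$. Bourgain showed that, almost surely, for every system and every $g\in L^r$, $r>1$,
\begin{equation}\label{Bourgain}
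\frac1N\sum_{n\le N}S^{a_n}g\to \Pi_Sg\qquad\mu\text{-a.e.},
\end{equation}
where $\Pi_S$ is the conditional expectation onto the $S$-invariant functions; see \cite[\S 8]{B0} and \cite{RW}. The first bilinear result is due to Frantzikinakis, Lesigne and Wierdl.

\begin{theorem}[{\cite[Theorem 1.1]{FLW}}]
Let $0<\alpha<1/14$ and $b_n=n$. Almost surely, for every commuting system and all $f,g\in L^\infty(X)$, the averages \eqref{avg} converge to $\Pi_Tf\cdot\Pi_Sg$ $\mu$-a.e.
\end{theorem}

The same authors later reached $\alpha<1/2$ when $T=S$ \cite{FLW2}. Donoso, Mondal and Saavedra-Araya \cite{DMS} allowed weakly dependent $X_n$, again for $\alpha<1/14$.

In the introduction to \cite{FLW} it is predicted that every $\alpha<1$ is admissible, that $b_n$ may be any polynomial, and that $b_n$ may be a second, independent random sequence. The last question is Problem 33 in Frantzikinakis's list \cite{Fr}. The argument of \cite{FLW} depends on the linearity of $b_n$. We know of no earlier pointwise theorem for general systems, for any exponents, when $b_n$ is a polynomial of degree at least two or an independent sparse random sequence.

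Our main result settles the polynomial problem in the full range.

\begin{theorem}\label{Main}
Let $0<\alpha<1$. Almost surely, the following holds. For every $p\in\Z[n]$, every commuting system, and all $f,g\in L^\infty(X)$,
\[
\lim_{N\to\infty}\frac1N\sum_{n\le N}T^{p(n)}f\cdot S^{a_n}g
=\Big(\lim_{N\to\infty}\frac1N\sum_{n\le N}T^{p(n)}f\Big)\cdot\Pi_Sg\qquad\mu\text{-a.e.}
\]
\end{theorem}

The limit on the right exists by Bourgain's polynomial ergodic theorem \cite{B1}, which holds for $f\in L^r$, $r>1$. Our second result treats two random sequences, one of which may be as sparse as we like.

\begin{theorem}\label{Two}
Let $\{a_n\}$, $\{b_n\}$ be independent random sequences of exponents $\alpha,\beta\in(0,1)$, with $\min(\alpha,\beta)<1/2$. Almost surely, for every commuting system and all $f,g\in L^\infty(X)$, the averages \eqref{avg} converge to $\Pi_Tf\cdot\Pi_Sg$ $\mu$-a.e.
\end{theorem}

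\begin{remark}
The proofs give a power saving. If $b_n=p(n)$, or if $\{b_n\}$ is as in Theorem \ref{Two} with $\beta<1/2$, there is an $\epsilon>0$ such that almost surely, uniformly over commuting systems,
\begin{equation}\label{power}
\|A_N(f,g-Sg)\|_{L^1(X)}\le C_\omega N^{-\epsilon}\|f\|_\infty\|g\|_\infty .
\end{equation}
\end{remark}

Our starting point is an idea of Krause and Zorin-Kranich \cite{KZ}. A weight that depends on the index $n$ of $a_n$ is predictable, so martingale inequalities apply, and these are strong enough to survive a union bound over a subexponential family of weights. In \eqref{avg} the weight $f(T^{b_n}x)$ belongs to no such family. We show that if the averages are large, then they remain large after the functions are replaced by members of subexponential families fixed in advance. This rests on a deterministic entropy estimate, Proposition \ref{KEY}. For polynomials we apply it twice, once in the direction of each transformation.

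Theorem \ref{Two} leaves open the case $\alpha,\beta\ge1/2$. The reason is a count of parameters. For $n\approx K$ the gaps of $\{b_n\}$ have size about $K^{\beta/(1-\beta)}$, and this is roughly the entropy of the family that we construct. Our union bound can only absorb entropy smaller than $K$.

The paper has three further sections.\\
\S\ref{sec:prelim} collects notation, standard tools, and estimates for random sequences;\\
\S\ref{sec:key} proves the entropy estimate;\\
\S\ref{sec:proof} deduces Theorems \ref{Main} and \ref{Two}.

\subsection{Related Ideas}
Combining structure in several directions into joint structure, as in Lemma \ref{double}, is in the spirit of the concatenation theorems of Tao and Ziegler \cite{TZ}; see \cite{PP,KKL} for quantitative versions for box norms. We borrow from Peluse and Prendiville \cite{PP} the device of replacing a function by its dual function. Lemma \ref{nets} consists of Maurey's empirical method \cite{Pi} and the greedy argument of Frieze and Kannan \cite{FK}, whose paper also uses sampling to recover the structure of a matrix.

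\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and Tools}
Write $[H]=\{1,\dots,H\}$, $\Z_Q=\Z/Q\Z$ and $e(t)=e^{2\pi it}$. The symbol $\EE$ denotes the average over a finite set, while $\mathbf P,\mathbf E$ refer to $\omega$. Norms and inner products on finite sets use the uniform probability measure. Accordingly, an operator $R$ has kernel $R(t,t')$ if $R\phi(t)=\EE_{t'}R(t,t')\phi(t')$, and then $\tr R=\EE_tR(t,t)$. A function is \emph{$1$-bounded} if it takes values in $[-1,1]$.

By $A\lesssim B$ we mean $A\le CB$, where $C$ may depend on fixed parameters such as $\alpha$ and $p$, but not on the scale $K$ or on the functions involved. We write $A\approx B$ if $A\lesssim B\lesssim A$. The scale $K$ is always assumed large.

We need two concentration inequalities. The second is obtained from \cite[Theorem 7.1]{Tr} by passing to self-adjoint dilations and integrating the tail bound.

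\begin{proposition}[Freedman \cite{F}; Tropp \cite{Tr}]\label{mart}
Let $Z_1,\dots,Z_H$ be martingale differences.
\begin{enumerate}
\item[(a)] If they are $1$-bounded scalars whose conditional variances sum to at most $b$, then $\mathbf P(|\sum_iZ_i|\ge a)\le2\exp(-\frac{a^2}{2(a+b)})$ for $a>0$.
\item[(b)] If they are $P\times P$ matrices of operator norm at most $1$, then $\mathbf E\|\sum_iZ_i\|\lesssim\sqrt{H\log(2P)}$.
\end{enumerate}
\end{proposition}

Let $\cD$ be a subset of a real Hilbert space. An \emph{$\eta$-net} is a subset of $\cD$ that comes within $\eta$ of every point of $\cD$. We let $\Ent(\cD,\eta)$ be the logarithm of the least size of an $\eta$-net.

\begin{lemma}\label{nets}
Let $\cE$ be a finite set of vectors of norm at most $R$, where $R\ge1$, and let $0<\eta,\lambda\le1$.
\begin{enumerate}
\item[(a)] If $\cD$ lies in the convex hull of $\cE$, then $\Ent(\cD,\eta)\lesssim R^2\eta^{-2}\log(2|\cE|)$.
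\item[(b)] Let $R=1$ and let $\cD$ lie in the unit ball. Suppose that whenever $G_1,G_2\in\cD$ and $\|G_1-G_2\|>\eta$, some $\psi\in\cE$ has $|\langle G_1-G_2,\psi\rangle|\ge\lambda$. Then $\Ent(\cD,\eta)\lesssim\lambda^{-2}\log(2|\cE|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By independent sampling and a variance computation, each point of the convex hull is within $\eta/2$ of an average of $\lceil4R^2\eta^{-2}\rceil$ elements of $\cE$. Choose a point of $\cD$ in each resulting ball that meets $\cD$.

(b) Starting from $G\in\cD$, subtract $\frac\lambda2\psi$ whenever the remainder has inner product at least $\lambda/2$ with some $\psi\in\pm\cE$. Each step lowers the squared norm by at least $\lambda^2/4$, so there are at most $4\lambda^{-2}$ steps. If $G_1,G_2$ produce the same list of vectors $\psi$, then $|\langle G_1-G_2,\psi\rangle|<\lambda$ for all $\psi\in\cE$, and so $\|G_1-G_2\|\le\eta$.
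\end{proof}

The next quantity measures how evenly sums of a sequence fill a group.

\begin{definition}
For a map $u$ from a finite set $\Lambda$ to a finite abelian group $\Gamma$, and an integer $m\ge1$, set
\[ \kappa_m(u):=\sum_{\chi\in\widehat\Gamma}\big|\EE_{l\in\Lambda}\chi(u(l))\big|^{2m}. \]
\end{definition}

Thus $\kappa_m(u)/|\Gamma|$ is the proportion of $2m$-tuples with $u(l_1)+\dots+u(l_m)=u(l_1')+\dots+u(l_m')$. Equivalently, $\kappa_m(u)$ is the squared $L^2$ norm of the density of $u(l_1)+\dots+u(l_m)$. It is at least $1$, it does not increase with $m$, and it is unchanged if $u$ is translated or negated.

Regard $w\in\Lambda^B$ as a map $[B]\to\Lambda$. For uniformly random $w$, the $2s$-th moment of $\EE_{i\in[B]}\chi(u(w_i))-\EE_l\chi(u(l))$ is $O_s(B^{-s})$. Summing over $\chi$ gives
\begin{equation}\label{sample}
\EE_{w\in\Lambda^B}\,\kappa_s(u\circ w)\lesssim_s\kappa_m(u)\qquad\text{if }s\ge m\text{ and }B^s\ge|\Gamma|.
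\end{equation}

Finally, we use Vinogradov's mean value theorem \cite[Theorem 1.1]{BDG}. For $m\ge d(d+1)/2$, the system
\[ l_1^j+\dots+l_m^j-l_{m+1}^j-\dots-l_{2m}^j=0,\qquad1\le j\le d, \]
has at most $H^{2m-d(d+1)/2+o(1)}$ solutions in $[H]^{2m}$. By Cauchy--Schwarz the same bound holds for any right-hand sides. It follows that
\begin{align}
\kappa_m(u)&\le H^{o(1)}&&\text{for }u(l)=(l,\dots,l^d)\in\textstyle\prod_{j\le d}\Z_{2H^j},\ l\in[H],\label{V1}\\
\kappa_m(p)&\le K^{o(1)}&&\text{for }p:(K,2K]\cap\Z\to\Z_P,\ \deg p=d,\ P\approx K^d.\label{V2}
\end{align}
Indeed, each congruence splits into $O(1)$ equations. In \eqref{V2} the first $d-1$ signed power sums can be chosen in $O(K^{d(d-1)/2})$ ways, and the equation then determines the last one.

\subsection{Random Sequences}
Put $L:=K^{\alpha/(1-\alpha)}$. By the strong law of large numbers, $a_n/n^{1/(1-\alpha)}$ tends almost surely to a positive constant. So there are $c_0,C_0>0$, depending only on $\alpha$, such that almost surely $c_0KL\le a_K\le a_{2K}\le C_0KL$ for all large $K$. Let $\cF_k$ be the $\sigma$-algebra generated by $a_1,\dots,a_k$, and let $\Omega_K:=\{a_K\ge c_0KL\}\in\cF_K$.

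\begin{lemma}\label{gaps}
On $\Omega_K$, for $k\ge K$, $q\ge1$, $n\in\Z$, and $1$-bounded $\psi$ on $\Z$,
\begin{align}
\big|\mathbf E\big(\psi(a_{k+1})-\psi(a_{k+1}+1)\mid\cF_k\big)\big|&\lesssim L^{-1},\label{drift}\\
\mathbf P(a_{k+q}=n\mid\cF_k)&\lesssim L^{-1}q^{-1/2}.\label{anti}
\end{align}
\end{lemma}
\begin{proof}
For $n>a_k$, the conditional probability that $a_{k+1}=n$ is $\sigma_n\prod_{a_k<i<n}(1-\sigma_i)$. This decreases in $n$ and is $O(1/L)$. Summation by parts gives \eqref{drift}.

The probability in \eqref{anti} vanishes unless $n>a_k$. In that case it equals $\sigma_n\mathbf P(Z=q-1)$, where $Z=\sum_{a_k<i<n}X_i$ and $a_k$ is regarded as fixed. We may assume $q\ge4$. If $\mathbf EZ\le q/2$, Chebyshev's inequality gives $\mathbf P(Z=q-1)\lesssim1/q$. Otherwise $Z$ has variance at least $q/4$, since $\sigma_i\le1/2$. Then $|\mathbf E\,e(\xi Z)|\le\exp(-\frac q2\sin^2\pi\xi)$, and Fourier inversion gives $\mathbf P(Z=q-1)\lesssim q^{-1/2}$.
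\end{proof}

\begin{lemma}\label{blocks}
Fix $0<\gamma\le1$ and let $H=\lfloor K^\gamma\rfloor$. There are an integer $m$ and non-random multiples of four $Q\approx HL$ with the following property. Almost surely, for all large $K$ and all $K\le k\le2K-H$, the map $v(l):=a_{k+l}-a_k$, $l\in[H]$, satisfies $0\le v<Q/4$, and $\kappa_m(v)\lesssim1$ in $\Z_Q$.
\end{lemma}
\begin{proof}
Take $Q=4\lceil C_1HL\rceil$ with $C_1$ large in terms of $\alpha$. On $[c_0KL,C_0KL]$ we have $\sigma_n\approx1/L$. Proposition \ref{mart}(a), a union bound and Borel--Cantelli show that almost surely, for large $K$,
\[ \Big|\sum_{n\in J}(X_n-\sigma_n)e(n\xi/Q)\Big|\le(H+|J|/L)^{2/3} \]
for all subintervals $J$ of this range and all $\xi\in\Z_Q$. Take $J=(a_k,a_{k+H}]$. The case $\xi=0$ gives $|J|\le C(\alpha)HL<Q/4$. For $0<|\xi|\le Q/2$, summation by parts gives $|\sum_{n\in J}\sigma_ne(n\xi/Q)|\lesssim Q/(L|\xi|)$. Hence
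\[ |\EE_le(v(l)\xi/Q)|\lesssim H^{-1/3}+|\xi|^{-1}. \]
Now sum $2m$-th powers, with $m$ so large that $H^{2m/3}\ge Q$.
\end{proof}

\section{A Key Proposition}\label{sec:key}
This section is deterministic. Let $\Gamma,\Gamma'$ be finite abelian groups, $\Lambda$ a finite set, and $u:\Lambda\to\Gamma$, $v:\Lambda\to\Gamma'$ two maps. Let $\cB$ be a finite, non-empty family of functions on $\Gamma\times\Lambda$, each of the form
\begin{equation}\label{rank1}
\Phi(t,l)=\phi(t)\,\phi'(t+u(l)),\qquad\phi,\phi'\text{ $1$-bounded}.
\end{equation}
We write $\cD(u,v,\cB)$ for the set of all \emph{dual functions}
\[ G(t,z)=\EE_{l\in\Lambda}\Phi_{z-v(l)}(t,l),\qquad(t,z)\in\Gamma\times\Gamma', \]
where $\Phi_y\in\cB$ is chosen freely for each $y\in\Gamma'$. The trivial bound for the entropy of this set is $|\Gamma'|\log|\cB|$. The proposition essentially replaces $|\Gamma'|$ by $\kappa_m(v)$.

\begin{proposition}\label{KEY}
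For all $m\ge1$ and $\delta>0$ there is $0<c\le\delta$ such that the following holds for $K\ge K_0(m,\delta)$. If $|\Gamma|,|\Gamma'|,|\Lambda|\le K^m$ and $\kappa_m(u)\le K^c$, then in $L^2(\Gamma\times\Gamma')$
\[ \Ent\big(\cD(u,v,\cB),K^{-c}\big)\le K^\delta\,\kappa_m(v)\log(K|\cB|). \]
\end{proposition}

We prepare for the proof with a $TT^*$ construction, which builds a bounded positive kernel from a few coefficients of an operator. Fix integers $B,s\ge1$. Given $x\in\Gamma^B$ and $1$-bounded functions $\varphi=(\varphi_1,\dots,\varphi_B)$ on $\Gamma$, define operators on $L^2(\Gamma)$ by
\[ V\phi(t):=\EE_{i\in[B]}\varphi_i(t)\phi(t+x_i),\qquad\rho[x,\varphi]:=\kappa_s(x)^{-1}(V^*V)^s. \]

\begin{lemma}\label{kernel}
\begin{enumerate}
\item[(a)] The operator $\rho[x,\varphi]$ is positive semidefinite, and its kernel is $1$-bounded. The entry at $(t,t')$ is a combination of products of $2s$ values $\varphi_i(t'')$. The coefficients are non-negative, have sum at most $1$, and depend only on $x,t,t'$.
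\item[(b)] Suppose $s\ge m$ and $B^s\ge|\Gamma|$. Let $M\phi(t)=\EE_{l\in\Lambda}\varphi_l(t)\phi(t+u(l))$ with $1$-bounded $\varphi_l$. If $\|\phi\|_2\le1$, then
\[ \|M\phi\|_2^{2s}\lesssim_s\kappa_m(u)\,\EE_{w\in\Lambda^B}\big\langle\rho[u\circ w,(\varphi_{w_i})_i]\,\phi,\phi\big\rangle. \]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Expand $(V^*V)^s$. The sum of the coefficients at $(t,t')$ is the kernel obtained when all $\varphi_i\equiv1$. That is a convolution kernel with Fourier coefficients $|\EE_i\chi(x_i)|^{2s}$, so it is at most $\kappa_s(x)$.

(b) Let $V_w$ be the operator built from the sample $w$. Then $\EE_wV_w=M$, so convexity and Cauchy--Schwarz give
\[ \|M\phi\|_2^{2s}\le\big(\EE_w\|V_w\phi\|_2^s\big)^2\le\EE_w\kappa_s(u\circ w)\cdot\EE_w\frac{\|V_w\phi\|_2^{2s}}{\kappa_s(u\circ w)}. \]
The spectral theorem and H\"older's inequality give $\|V_w\phi\|_2^{2s}\le\langle(V_w^*V_w)^s\phi,\phi\rangle$. Now apply \eqref{sample}.
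\end{proof}

\begin{proof}[Proof of Proposition \ref{KEY}]
We introduce dual functions in which the shift $v(l)$ is replaced by a sum of $j$ shifts. For $j=m$ their entropy is bounded by sampling, and we then descend to $j=1$. Set
\[ \tau:=\frac\delta{3m},\qquad B:=\lceil K^\tau\rceil,\qquad\kappa:=\kappa_m(v), \]
and fix an integer $s\ge\max(m,m/\tau)$, so that $B^s\ge|\Gamma|,|\Gamma'|$.

Define families $\cB_j$ of $1$-bounded functions on $\Gamma\times\Lambda^j$ recursively, starting from $\cB_1:=\cB$. Given $\cB_j$, let $\cB_j':=\{(\Phi-\Phi')/2:\Phi,\Phi'\in\cB_j\}$. For $w\in\Lambda^B$, $\mathbf\Phi=(\Phi_1,\dots,\Phi_B)\in(\cB_j')^B$ and $\bk\in\Lambda^j$, put
\[ \rho_{w,\mathbf\Phi,\bk}:=\rho\big[u\circ w,(\Phi_i(\cdot,\bk))_i\big]. \]
Then $\cB_{j+1}$ consists of all functions
\begin{equation}\label{next}
(t,\bk,l)\mapsto\rho_{w,\mathbf\Phi,\bk}\big(t+u(l),t+u(r)\big)\,\rho_{w,\mathbf\Phi',\bk}\big(t+u(l),t+u(r')\big),
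\end{equation}
where $w\in\Lambda^B$, $r,r'\in\Lambda$ and $\mathbf\Phi,\mathbf\Phi'\in(\cB_j')^B$. Since $|\cB_{j+1}|\le|\Lambda|^{B+2}|\cB_j|^{4B}$,
\begin{equation}\label{size}
\log|\cB_j|\lesssim B^{m-1}\log(K|\cB|),\qquad1\le j\le m.
\end{equation}
Write $v(\bk)=v(k_1)+\dots+v(k_j)$, and let $\cD_j$ be the set of functions
\begin{equation}\label{dual}
G(t,z)=\EE_{\bk\in\Lambda^j}\Phi_{z-v(\bk)}(t,\bk),\qquad\Phi_y\in\cB_j .
\end{equation}
Let $\cD_j':=\{(G_1-G_2)/2:G_1,G_2\in\cD_j\}$. Its members have the form \eqref{dual} with $\Phi_y\in\cB_j'$.

Consecutive levels are linked by the following lemma, in which $\Delta_hG(t,z):=G(t,z)G(t,z+h)$.

\begin{lemma}\label{double}
Every $G\in\cD_j'$ satisfies
\[ \|G\|_2^{16s}\lesssim\kappa_m(u)^2\,\EE_{r,r'\in\Lambda}\max_{\psi\in\cD_{j+1}}\langle\Delta_{v(r)-v(r')}G,\psi\rangle. \]
\end{lemma}
\begin{proof}
For $z\in\Gamma'$, define an operator on $L^2(\Gamma)$ by
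\[ M^z\phi(t):=\EE_lG(t,z+v(l))\phi(t+u(l)). \]
Take any $\Phi\in\cB_j$ and fix its first $j-1$ labels. As a function of $t$ and the last label $l$, it equals $\langle\xi_t,\xi'_{t+u(l)}\rangle$ for some vectors $\xi_t,\xi_t'$ in the unit ball of a Euclidean space. For $j=1$ this is \eqref{rank1}. For \eqref{next}, write the two positive semidefinite kernels as Gram matrices and take tensor products. Expanding in coordinates and using Cauchy--Schwarz,
\[ \big|\EE_{t,l}\langle\xi_t,\xi'_{t+u(l)}\rangle G(t,z+v(l))\big|\le\|M^z\|. \]
Averaging shows that $|\langle G,G_1\rangle|\le\EE_z\|M^z\|$ for every $G_1\in\cD_j$. Hence
\begin{equation}\label{opnorm}
\|G\|_2^2\le\EE_z\|M^z\|.
\end{equation}

Now write $G=\EE_\bk G_\bk$, where $G_\bk(t,z)=\Phi_{z-v(\bk)}(t,\bk)$ and $\Phi_y\in\cB_j'$. Set
\[ \rho^z_{w,\bk}:=\rho\big[u\circ w,(G_\bk(\cdot,z+v(w_i)))_i\big]. \]
Fix $z$ and abbreviate $M=M^z$. Let $\zeta$ be a unit eigenvector of $MM^*$ for its largest eigenvalue, and let $\phi=M^*\zeta$. Then $\|\phi\|_2\le1$ and $\|M\phi\|_2=\|M\|^2$. The operator $M$ is the average over $\bk$ of the analogous operators for $G_\bk$. By convexity, Lemma \ref{kernel}(b), and positivity,
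\[ \|M\|^{4s}\lesssim\kappa_m(u)\,\EE_{w,\bk}\langle M\rho^z_{w,\bk}M^*\zeta,\zeta\rangle\le\kappa_m(u)\,\EE_{w,\bk}\tr(M\rho^z_{w,\bk}M^*). \]
Average in $z$, use \eqref{opnorm}, and write out the trace:
\[ \frac{\|G\|_2^{8s}}{\kappa_m(u)}\lesssim\EE_{w,\bk,t,z,l,r}\,G(t,z+v(l))\,\rho^z_{w,\bk}\big(t+u(l),t+u(r)\big)\,G(t,z+v(r)). \]
Replace $z$ by $z-v(r)$, so that the last factor does not depend on $r$. Cauchy--Schwarz in all the other variables gives
\[ \frac{\|G\|_2^{16s}}{\kappa_m(u)^2}\lesssim\EE_{w,\bk,t,z,l}\Big|\EE_r\,G(t,z-v(r)+v(l))\,\rho^{z-v(r)}_{w,\bk}\big(t+u(l),t+u(r)\big)\Big|^2. \]
Expand the square with a second variable $r'$. Put $h=v(r)-v(r')$, and substitute $z-v(r)=y+v(\bk)$. The right side becomes
\begin{equation}\label{expanded}
\EE_{w,r,r'}\,\EE_{y,t,\bk,l}\,\Delta_hG\big(t,y+v(\bk)+v(l)\big)\,\Psi_y(t,\bk,l),
\end{equation}
where
\[ \Psi_y(t,\bk,l)=\rho^{y+v(\bk)}_{w,\bk}\big(t+u(l),t+u(r)\big)\,\rho^{y+h+v(\bk)}_{w,\bk}\big(t+u(l),t+u(r')\big). \]
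The essential point is the identity
\[ G_\bk\big(\cdot,y+v(\bk)+v(w_i)\big)=\Phi_{y+v(w_i)}(\cdot,\bk), \]
in which the subscript of $\Phi$ does not depend on $\bk$. The same holds with $y+h$ in place of $y$. So for fixed $w,r,r',y$, the function $\Psi_y$ has the form \eqref{next}. The inner average in \eqref{expanded} is therefore $\langle\Delta_hG,\psi\rangle$ for some $\psi\in\cD_{j+1}$.
\end{proof}

Set $E_j:=K^{(3m-2j)\tau}\kappa\log(K|\cB|)$. We find $c_m\ge\dots\ge c_1>0$, depending only on $m$ and $\delta$, such that
\begin{equation}\label{claim}
\kappa_m(u)\le K^{c_j}\quad\Longrightarrow\quad\Ent(\cD_j,K^{-c_j})\le E_j.
\end{equation}
The case $j=1$ implies the proposition.

For $j=m$, the function \eqref{dual} is the average over $y\in\Gamma'$ of the functions
\[ (t,z)\mapsto|\Gamma'|\,\EE_\bk\mathbf 1_{y+v(\bk)=z}\,\Phi_y(t,\bk). \]
These have squared norm at most $\kappa$, and they come from a list of $|\Gamma'||\cB_m|$ functions. Lemma \ref{nets}(a) and \eqref{size} give \eqref{claim} with $c_m=\tau/4$.

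Suppose \eqref{claim} holds for $j+1$. Put $\eta=K^{-c_j}$ and $\lambda=\eta^{16s+3}$, with $c_j$ so small that $K^{-c_{j+1}}\le\lambda$, and assume $\kappa_m(u)\le\eta^{-1}$. Then $\cD_{j+1}$ has a $\lambda$-net $\mathcal N$ with $\log|\mathcal N|\le E_{j+1}$. Let $\mathcal V$ be the set of all operators
\[ Vg(t,z)=\EE_{i\in[B]}\psi_i(t,z)\,g(t,z+h_i) \]
with $\psi_i\in\mathcal N$, $h\in(\Gamma')^B$ and $\kappa_s(h)\le\lambda^{-2}\kappa$. These are contractions, and $\log|\mathcal V|\lesssim BE_{j+1}$.

We claim that for every $G\in\cD_j'$ with $\|G\|_2>\eta/2$,
\begin{equation}\label{detect}
\langle(V^*V)^sG,G\rangle\ge\lambda^{2s}\qquad\text{for some }V\in\mathcal V.
\end{equation}
Indeed, the average in Lemma \ref{double} is at least $3\lambda$. So there are $\psi_{r,r'}\in\mathcal N$ with
\[ \EE_{r,r'}\langle\Delta_{v(r)-v(r')}G,\psi_{r,r'}\rangle\ge2\lambda. \]
Sample $B$ independent pairs $(r_i,r_i')$, and take $\psi_i=\psi_{r_i,r_i'}$ and $h_i=v(r_i)-v(r_i')$. The quantity $\langle VG,G\rangle$ is at most $1$ and has mean at least $2\lambda$. By \eqref{sample}, the mean of $\kappa_s(h)$ is $O(\kappa_{2m}(v))=O(\kappa)$, so $\kappa_s(h)>\lambda^{-2}\kappa$ with probability less than $\lambda$. Hence some $V\in\mathcal V$ has $\|VG\|_2\ge\langle VG,G\rangle\ge\lambda$, which gives \eqref{detect}.

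Next fix $V\in\mathcal V$. It acts separately for each $t$, so
\[ (V^*V)^sG(t,z)=\EE_{z'}R_t(z,z')G(t,z') \]
for kernels $R_t$ depending only on $V$. Comparison with the case $\psi_i\equiv1$ gives $\EE_zR_t(z,z')^2\le\kappa_{2s}(h)\le\lambda^{-2}\kappa$. By \eqref{dual}, the set $(V^*V)^s\cD_j'$ lies in the convex hull of the functions
\[ (t,z)\mapsto R_t(z,z')\Phi(t,\bk),\qquad z'\in\Gamma',\ \Phi\in\cB_j',\ \bk\in\Lambda^j. \]
By Lemma \ref{nets}(a) and \eqref{size}, it has a $\frac12\lambda^{2s}$-net whose size has logarithm $O(\lambda^{-4s-2}E_{j+1})$.

Let $\cE$ be the union of these nets over $V\in\mathcal V$. It lies in the unit ball, and $\log|\cE|\lesssim\lambda^{-4s-2}BE_{j+1}$. If $G_1,G_2\in\cD_j$ and $\|G_1-G_2\|_2>\eta$, then \eqref{detect} gives a $\psi\in\cE$ with $\langle G_1-G_2,\psi\rangle\ge\lambda^{2s}$. By Lemma \ref{nets}(b),
\[ \Ent(\cD_j,\eta)\lesssim\lambda^{-8s-2}BE_{j+1}. \]
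For small enough $c_j$, this shows $\Ent(\cD_j,\eta)\le K^{2\tau}E_{j+1}=E_j$, and the induction is complete.
\end{proof}

\section{The Proofs of Theorems \ref{Main} and \ref{Two}}\label{sec:proof}
There are countably many integer polynomials, and constant ones are covered by \eqref{Bourgain}. So in Theorem \ref{Main} we fix $p$ of degree $d\ge1$ and put $b_n=p(n)$. In Theorem \ref{Two} we assume by symmetry that $\beta<1/2$.

From now on $K$ runs over the hundredth powers. We will show that for some $0<\epsilon\le1/100$, almost surely, for all large $K$,
\begin{equation}\label{goal}
\big\|\EE_{K<k\le2K}T^{b_k}f\cdot S^{a_k}(g-Sg)\big\|_{L^1(X)}\lesssim K^{-\epsilon}
\end{equation}
for all commuting systems and all $1$-bounded $f,g$.

Let us see that this suffices. Consecutive hundredth powers differ by $O(K^{0.99})$, so \eqref{goal} extends to all large integers $K$. Splitting $[N]$ dyadically gives \eqref{power}. Hence $A_N(f,g-Sg)\to0$ a.e.\ along $N=j^D$, for a fixed integer $D>1/\epsilon$. The summands are bounded and $(j+1)^D/j^D\to1$, so this convergence holds along all $N$.

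For general bounded $g$, put $g_R:=\EE_{r\in[R]}S^rg-\Pi_Sg$. Then $g-\Pi_Sg-g_R$ has the form $g'-Sg'$ with $g'$ bounded. Applying \eqref{Bourgain} to $|g_R|$, we get
\[ \int\limsup_N|A_N(f,g-\Pi_Sg)|\,d\mu\le\|f\|_\infty\|g_R\|_1, \]
and the right side tends to $0$ as $R\to\infty$. Finally, $A_N(f,\Pi_Sg)=\Pi_Sg\cdot\EE_{n\le N}T^{b_n}f$, which has the asserted limit by \cite{B1} or by \eqref{Bourgain}.

We next transfer \eqref{goal} to finite groups. For a function of $y\in\Z_Q$, possibly depending on other variables, write
\[ \partial\psi(y):=\tfrac12\big(\psi(y)-\psi(y+1)\big), \]
and let $\partial^*$ be the adjoint. Both operators are contractions on $L^2$ and $L^\infty$. Let $\cD^\pm(u,v)$ be the set $\cD(u,v,\cB)$ in which $\cB$ consists of all functions \eqref{rank1} with $\pm1$-valued $\phi,\phi'$. In this case $|\cB|\le4^{|\Gamma|}$.

\begin{lemma}\label{transfer}
Let $P,Q$ be multiples of four. For $i$ in a finite set, let $u_i,v_i:\Lambda\to\Z$ satisfy $|u_i|\le P/4$ and $0\le v_i<Q/4$. Then for $1$-bounded $f_i,g$ on a commuting system,
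\[ \EE_i\big\|\EE_lT^{u_i(l)}f_i\cdot S^{v_i(l)}(g-Sg)\big\|_{L^1(X)}\le8\max\|\partial^*\EE_iG_i\|_{L^2(\Z_P\times\Z_Q)}, \]
where the maximum is over all choices of $G_i\in\cD^\pm(u_i,v_i)$.
\end{lemma}
\begin{proof}
For $x\in X$, set $g_x(t,y)=g(T^tS^yx)$ and $f_{i,x}(t,y)=f_i(T^tS^yx)$ on $[P]\times[Q]$, which we identify with $\Z_P\times\Z_Q$. If $P/4<t\le3P/4$ and $1\le y\le Q/2$, the $i$-th average at the point $T^tS^yx$ equals
\[ 2\,\EE_lf_{i,x}(t+u_i(l),y)\,\partial g_x(t,y+v_i(l)). \]
These pairs $(t,y)$ make up a quarter of the group. By invariance of $\mu$, the left side is therefore at most
\[ 8\int\EE_{i,y,t}\big|\EE_lf_{i,x}(t+u_i(l),y)\,\partial g_x(t,y+v_i(l))\big|\,d\mu(x). \]
For each $x,i,y$, remove the absolute value by a choice of signs $\phi(t)$. By linearity we may then replace $f_{i,x}(\cdot,y)$ by a $\pm1$-valued $\phi'$ without decreasing the expression. So the integrand is at most $\langle\partial g_x,\EE_iG_i\rangle\le\|\partial^*\EE_iG_i\|_2$ for some $G_i\in\cD^\pm(u_i,v_i)$.
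\end{proof}

\subsection{Polynomial Iterates}
Let $\Lambda=(K,2K]\cap\Z$ and $v(k)=a_k-a_K$. Choose a multiple of four $P\approx K^d$ with $|p|\le P/4$ on $\Lambda$. Take $Q\approx KL$ from Lemma \ref{blocks} with $\gamma=1$. Set
\[ H:=\lfloor K^{1/(50d^2)}\rfloor,\qquad q:=\lfloor K/H\rfloor. \]
Fix $m$ so large that Lemma \ref{blocks}, \eqref{V1} and \eqref{V2} apply, and that $H^m\ge P,Q$. Let $c$ be given by Proposition \ref{KEY} for this $m$ and $\delta=1/100$.

Apart from fewer than $H$ points, $\Lambda$ is the disjoint union of the progressions
\[ \{k_i+ql:l\in[H]\},\qquad k_i:=K+i-q,\quad i\in[q]. \]
Put $v_i(l):=v(k_i+ql)\in\Z_Q$, and call $i$ \emph{good} if $\kappa_m(v_i)\le K^{0.6}$.

\begin{lemma}\label{good}
Almost surely, for all large $K$, the proportion of $i\in[q]$ that are not good is at most $K^{-0.05}$.
\end{lemma}
\begin{proof}
Work on the event $\Omega_K\cap\{v(2K)<Q\}$, which almost surely holds for large $K$. The proportion of pairs of $m$-tuples in $[H]$ that are rearrangements of each other is $O(H^{-m})$. For any other pair, the equation counted by $\kappa_m(v_i)$ reads $\sum_ln_lv_i(l)\equiv0\pmod Q$, where $|n_l|\le m$, $\sum_ln_l=0$, and not all $n_l$ vanish.

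Let $l$ be the largest index with $n_l\ne0$. Then $l\ge2$. Given $\cF_{k_i+q(l-1)}$, the congruence leaves at most $m$ values for $a_{k_i+ql}$ in $(a_K,a_K+Q)$. By \eqref{anti}, the integral of $\kappa_m(v_i)$ over our event is
\[ \lesssim Q\big(H^{-m}+L^{-1}q^{-1/2}\big)\lesssim K^{0.51}. \]
Since $\sum_KK^{-0.04}<\infty$ over hundredth powers, Markov's inequality and Borel--Cantelli give $\EE_i\kappa_m(v_i)\le K^{0.55}$ for large $K$. A second application of Markov's inequality proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
For functions on $\Z_P\times\Z_Q$, define
\[ \cT(f_0,f_1,f_2):=\EE_{t,y}\EE_{k\in\Lambda}f_0(t,y)\,f_1(t+p(k),y)\,\partial f_2(t,y+v(k)). \]
We call $f(t,\cdot)$ a \emph{row} and $f(\cdot,y)$ a \emph{column} of $f$. Let $\eta=K^{-\epsilon}$, with $\epsilon$ small. Below, $C$ denotes constants that may change from line to line but do not depend on $\epsilon$. By Lemma \ref{blocks} and \eqref{V2}, we may assume $\kappa_m(v),\kappa_m(p)\le\eta^{-1}$.

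Apply Lemma \ref{transfer} with a single index, and with $S^{a_K}g$ in place of $g$. To prove \eqref{goal}, it suffices to rule out the existence of $\pm1$-valued $f_0,f_1$ for which
\[ G(t,z):=\EE_{k\in\Lambda}f_0(t,z-v(k))\,f_1(t+p(k),z-v(k)) \]
satisfies $\|\partial^*G\|_2\ge\eta$. Suppose they exist. Then
\begin{equation}\label{start}
\cT(f_0,f_1,\partial^*G)=\|\partial^*G\|_2^2\ge\eta^2.
\end{equation}
We replace the three arguments of $\cT$ in turn, using families that do not depend on $\omega$.

\medskip\noindent\emph{Step 1: the rows of the third function.}
Let $G_i$ be defined like $G$, with $k$ restricted to the $i$-th progression. Then $G=\EE_iG_i+O(H/K)$. By \eqref{start} and Lemma \ref{good}, some good $i$ has $\cT(f_0,f_1,\partial^*G_i)\ge\eta^2/2$.

Let $\Gamma=\prod_{j\le d}\Z_{2H^j}$ and $u(l)=(l,\dots,l^d)$, so that $|\Gamma|\lesssim K^{0.02}$. For every map $v':[H]\to\Z_Q$ with $\kappa_m(v')\le K^{0.6}$, fix a $K^{-c}$-net of $\cD^\pm(u,v')$ of least size. By \eqref{V1} and Proposition \ref{KEY}, the logarithm of its size is $O(K^{0.63})$. Let $\cC_0$ be the set of all translates of all rows of all members of these nets. There are at most $Q^H$ maps $v'$, so
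\[ \log|\cC_0|\le K^{2/3}. \]

Write $p(k_i+ql)=p(k_i)+\theta\cdot(l,\dots,l^d)$ with $\theta\in\Z^d$. Identify $\Gamma$ with the box $0\le x_j<2H^j$. For $t\in\Z_P$ and $y\in\Z_Q$, set
\[ \phi_y(x)=f_0(t+\theta\cdot x,y),\qquad\phi_y'(x)=f_1(t+p(k_i)+\theta\cdot x,y). \]
For fixed $t$, these define a member of $\cD^\pm(u,v_i)$. It agrees with $(x,z)\mapsto G_i(t+\theta\cdot x,z)$ on the smaller box $0\le x_j<H^j$, where adding $u(l)$ causes no wrap-around. Approximate it by a member of the net, restrict to the smaller box, and average over $t$. This gives
\[ \EE_t\min_{\psi\in\cC_0}\|G_i(t,\cdot)-\psi\|_2^2\le2^dK^{-2c}. \]
Put $\cC:=\partial^*\cC_0$. For small $\epsilon$, we obtain a function $g_2$ with all rows in $\cC$ and
\[ \cT(f_0,f_1,g_2)\ge\eta^2/4. \]

\medskip\noindent\emph{Step 2: the rows of the first function.}
For $y\in\Z_Q$, define
\[ M^y\phi(t):=\EE_k\,\partial g_2(t,y+v(k))\,\phi(t+p(k)),\qquad\zeta_y:=M^yf_1(\cdot,y). \]
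The functions $\zeta_y$ are $1$-bounded, $\EE_y\|\zeta_y\|_2\ge\eta^2/4$, and $\|(M^y)^*\zeta_y\|_2\ge\|\zeta_y\|_2^2$. The adjoint $(M^y)^*$ has the form in Lemma \ref{kernel}(b), with shifts $-p(k)$ and coefficients $\varphi_k(t)=\partial g_2(t-p(k),y+v(k))$. Apply that lemma with $B=H$ and $s=m$, and average in $y$. We find a sample $w$, independent of $y$, whose kernels $\rho^y$ satisfy
\[ \EE_{y,t,t'}\,\zeta_y(t)\rho^y(t,t')\zeta_y(t')\ge\eta^C. \]
Fix a $t'$ for which the average over $y,t$ is at least $\eta^C$. This average equals $\cT(f_0',f_1',g_2)$, where
\[ f_0'(t,y)=\rho^y(t,t'),\qquad f_1'(t,y)=\zeta_y(t')f_1(t,y). \]

Let $\cC'$ consist of $0$ and all products of $2m$ members of $\partial\cC$, so that $\log|\cC'|\lesssim K^{2/3}$. Since $\cC$ is translation invariant, Lemma \ref{kernel}(a) shows that each row of $f_0'$ lies in the convex hull of $\cC'$. The form $\cT$ is a sum of linear functionals of the separate rows of its first argument. So there is a function $g_0$ with all rows in $\cC'$ and
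\[ \cT(g_0,f_1',g_2)\ge\eta^C. \]

\medskip\noindent\emph{Step 3: the columns of the second function.}
We have $\cT(g_0,\cdot,g_2)=\langle\cdot,F\rangle$, where
\[ F(t,y):=\EE_{k\in\Lambda}\,g_0(t-p(k),y)\,\partial g_2(t-p(k),y+v(k)). \]
Hence $\cT(g_0,F,g_2)=\|F\|_2^2\ge\eta^C$. For $w\in\Lambda^H$, let $F_w$ be the same average taken over $k=w_1,\dots,w_H$, so that $F=\EE_wF_w$. By \eqref{sample} and Markov's inequality, some $w$ satisfies
\[ \cT(g_0,F_w,g_2)\ge\eta^C,\qquad\kappa_m(v\circ w),\ \kappa_m(p\circ w)\le\eta^{-C}\le K^c, \]
provided $\epsilon$ is small.

We now use Proposition \ref{KEY} with the coordinates exchanged: $\Gamma=\Z_Q$ and $\Gamma'=\Z_P$. For $u':[H]\to\Z_Q$, let
\[ \cB(u'):=\big\{(y,l)\mapsto\phi(y)\phi'(y+u'(l)):\phi\in\cC',\ \phi'\in\partial\cC\big\}. \]
By Steps 1 and 2, the function $(y,t)\mapsto F_w(t,y)$ belongs to $\cD(v\circ w,p\circ w,\cB(v\circ w))$.

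For every pair of maps $u':[H]\to\Z_Q$, $v':[H]\to\Z_P$ with $\kappa_m(u'),\kappa_m(v')\le K^c$, fix a $K^{-c}$-net of $\cD(u',v',\cB(u'))$ of least size. The logarithm of its size is $O(K^{0.02+2/3})$. Let $\cC''$ consist of all translates of the functions on $\Z_P$ obtained by fixing $y$ in a member of one of these nets. There are at most $(PQ)^H$ pairs of maps, so
\[ \log|\cC''|\le K^{3/4}. \]
Approximating $F_w$, we obtain a function $g_1$ with all columns in $\cC''$ and $\cT(g_0,g_1,g_2)\ge\eta^C$. Fixing a suitable $(t,y)$, we conclude that
\begin{equation}\label{large}
\max_{\phi\in\cC'',\,\psi\in\cC}\big|\EE_{K<k\le2K}\,\phi(p(k))\,\partial\psi(a_k-a_K)\big|\ge K^{-C\epsilon}.
\end{equation}

\medskip\noindent\emph{Step 4: the martingale.}
The families $\cC$ and $\cC''$ do not depend on $\omega$. Fix $\phi\in\cC''$ and $\psi\in\cC$, and condition on $\cF_K$ within $\Omega_K$. The $k$-th term in \eqref{large} is $1$-bounded and $\cF_k$-measurable. By \eqref{drift}, its conditional expectation given $\cF_{k-1}$ is $O(1/L)$. After subtracting these expectations, Proposition \ref{mart}(a) bounds the average by $K^{-1/10}+O(1/L)$, outside an event of probability at most $2\exp(-c'K^{4/5})$, with $c'>0$ absolute.

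There are at most $\exp(2K^{3/4})$ pairs $(\phi,\psi)$. By the union bound and Borel--Cantelli, the left side of \eqref{large} is almost surely $O(K^{-1/10}+L^{-1})$ for large $K$. For small $\epsilon$ this contradicts \eqref{large}. Thus \eqref{goal} holds, and Theorem \ref{Main} follows.
\end{proof}

\subsection{Two Random Iterates}
\begin{proof}[Proof of Theorem \ref{Two}]
Let $L'=K^{\beta/(1-\beta)}$. Since $\beta<1/2$, we can fix $\gamma>0$ with $\beta/(1-\beta)+4\gamma<1$. Put $H=\lfloor K^\gamma\rfloor$ and $q=\lfloor K/H\rfloor$. This time we use blocks of consecutive indices. For $i\in[q]$ and $l\in[H]$, set
\[ k_i=K+(i-1)H,\qquad u_i(l)=b_{k_i+l}-b_{k_i},\qquad v_i(l)=a_{k_i+l}-a_{k_i}. \]
Lemma \ref{blocks}, applied to both sequences, gives $P\approx HL'$, $Q\approx HL$ and $m$ such that almost surely, for large $K$ and all $i$,
\[ 0\le u_i<P/4,\qquad0\le v_i<Q/4,\qquad\kappa_m(u_i),\,\kappa_m(v_i)\le\log K. \]
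We may assume $P,Q\le K^m$.

Apply Proposition \ref{KEY} with $\delta=\gamma$. For every pair of maps $u':[H]\to\Z_P$, $v':[H]\to\Z_Q$ with $\kappa_m(u'),\kappa_m(v')\le\log K$, fix a $K^{-c}$-net of $\cD^\pm(u',v')$ of least size. Let $\cC$ be the image under $\partial^*$ of the union of these nets. It does not depend on $\omega$, and
\begin{equation}\label{count}
\log|\cC|\lesssim L'H^2\log K.
\end{equation}

Split the average in \eqref{goal} into the $q$ blocks, with error $O(H/K)$, and compose the $i$-th block with $S^{-a_{k_i}}$. By Lemma \ref{transfer}, with $f_i=T^{b_{k_i}}S^{-a_{k_i}}f$, it suffices to bound $\|\partial^*G\|_2$ for $G=\EE_iG_i$, $G_i\in\cD^\pm(u_i,v_i)$. For $\psi\in\cC$, define operators on $L^2(\Z_P)$ by
\[ M_\psi^{i,y}\phi(t):=\EE_{l\in[H]}\,\partial\psi(t,y+v_i(l))\,\phi(t+u_i(l)). \]
Approximating each $\partial^*G_i$ by a member of $\cC$, we get
\begin{equation}\label{last}
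\begin{aligned}
\|\partial^*G\|_2^2=\EE_i\langle\partial\partial^*G_i,G\rangle
&\le K^{-c}+\max_{\psi\in\cC}\langle\partial\psi,G\rangle\\
&\le K^{-c}+\max_{\psi\in\cC}\EE_i\EE_y\|M_\psi^{i,y}\|.
\end{aligned}
\end{equation}

Fix $\psi$. Condition on the whole sequence $\{b_n\}$, and on $\cF_K$ within $\Omega_K$. The $l$-th summand of $M_\psi^{i,y}$ is a contraction and is $\cF_{k_i+l}$-measurable. It is a diagonal matrix times a fixed shift, so by \eqref{drift} its conditional expectation given $\cF_{k_i+l-1}$ has norm $O(1/L)$. Proposition \ref{mart}(b) gives
\[ \mathbf E\big(\EE_y\|M_\psi^{i,y}\|\ \big|\ \cF_{k_i}\big)\lesssim H^{-1/3}+L^{-1}. \]
The variables $\EE_y\|M_\psi^{i,y}\|$ lie in $[0,1]$ and are $\cF_{k_i+H}$-measurable. Applying Proposition \ref{mart}(a) in the index $i$, we obtain
\[ \EE_i\EE_y\|M_\psi^{i,y}\|\lesssim H^{-1/3}+L^{-1} \]
outside an event of probability at most $2\exp(-c'KH^{-5/3})$.

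By \eqref{count} and the choice of $\gamma$, we have $\log|\cC|=o(KH^{-5/3})$. The union bound and Borel--Cantelli therefore show that \eqref{last} is almost surely $O(K^{-c}+H^{-1/3}+L^{-1})$ for large $K$. This proves \eqref{goal}, and Theorem \ref{Two} follows.
\end{proof}

\end{document}
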